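# Perfect screening and Friedel oscillations for impurities of arbitrary strength in the zero-temperature electron gas

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a charged impurity in the three-dimensional electron gas at zero temperature, in the reduced Hartree–Fock model with Coulomb interaction. The impurity is any compactly supported finite measure, for instance a point nucleus of any charge. We prove that the nonlinear self-consistent equation has a unique solution, which gives the unique ground state. The impurity is screened completely and the Friedel sum rule holds. The density and the potential have tails $r^{-3}\cos(2k_Fr+\varphi)$, whose amplitude and phase we identify exactly. No smallness assumption is made on the impurity or on the interaction.

## 1. Introduction

Friedel [8] predicted three things about a charge placed in a metal at zero temperature: it is screened completely, it fixes the total phase shift at the Fermi level, and its screening cloud has an oscillating $r^{-3}$ tail. We prove these statements in the reduced Hartree–Fock (rHF) model of the homogeneous electron gas. Periodic metals and exchange terms are not treated.

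### 1.1 The model

Fix $k_F>0$, $\mu=k_F^2$ and a coupling constant $g>0$. Potentials and densities are real-valued throughout. For $V\in L^2(\mathbb R^3)$ put
$$H_V=-\Delta+V,\qquad R_V(z)=(H_V-z)^{-1},\qquad P_V=\mathbf 1(H_V\le\mu).$$
The operator $H_V$ is self-adjoint on $H^2$ and bounded below. Hence $P_V$ maps $L^2$ to $H^2$ and $H^{-2}$ to $L^2$, and it has the bounded continuous kernel $P_V(x,y)=\langle P_V\delta_x,P_V\delta_y\rangle$. The induced density is
$$\rho[V](x)=P_V(x,x)-P_0(x,x).$$
For a finite signed measure $\nu$, the rHF equation is
$$-\Delta V=g\,(\rho[V]-\nu)\quad\text{in }\mathcal D'(\mathbb R^3).\tag{1}$$
Spin and physical constants are absorbed into $g$ and $\nu$.

To define the energy we follow [7]. Let $\mathcal Q$ be the set of self-adjoint $Q$ with $0\le P_0+Q\le1$ and
$$\operatorname{Kin}(Q):=\operatorname{tr}\,|H_0-\mu|^{1/2}(Q^{++}-Q^{--})|H_0-\mu|^{1/2}<\infty,$$
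where $Q^{--}=P_0QP_0$ and $Q^{++}=(1-P_0)Q(1-P_0)$. Let $\rho_Q$ be the density of $Q$ and let $\tilde\nu=(1-\Delta)^{-1}\nu$. Set
$$\mathcal E(Q)=\operatorname{Kin}(Q)-g\int\tilde\nu\rho_Q+\frac g2\|\rho_Q-\tilde\nu\|_{\dot H^{-1}}^2\in(-\infty,+\infty].$$
If $\nu\in\dot H^{-1}$, this differs by a constant from the usual energy $\operatorname{Kin}(Q)+\frac g2\|\rho_Q-\nu\|^2_{\dot H^{-1}}$. Our form omits the infinite self-energy of point charges.

### 1.2 Previous results

* In linear response, screening and oscillations go back to Lindhard [16] and Langer and Vosko [14].
* For insulators, Cancès, Deleurence and Lewin [4] constructed the rHF defect state. Cancès and Lewin [6] showed that screening is only partial. Both works need a spectral gap.
* At positive temperature, Levitt [15] proved total screening of small defects. He lists metals at zero temperature as open, with Friedel oscillations as a particular challenge [15, Remark 1.5].
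* At zero temperature, Frank, Lewin, Lieb and Seiringer [7] defined and bounded the relative energy of the Fermi sea in a given potential.
* Building on [7], Cancès, Cao and Stoltz [3] proved existence of rHF minimizers for slab defects, and noted that their method adapts to local defects. They derived the self-consistent equation and uniqueness of the minimizer only for Yukawa interactions. They observed Friedel oscillations numerically.
* For a given, sufficiently decaying potential, Kohmoto, Koma and Nakamura [13] identified the displaced charge with the spectral shift. This does not relate either quantity to the impurity charge.

### 1.3 New results

We write $(\phi,\psi)=\int\phi\psi$, without complex conjugation, and
$$\widehat F(q)=\lim_{L\to\infty}\int_{|x|<L}F(x)e^{-iq\cdot x}dx,\qquad e_\omega(y)=e^{-ik_F\omega\cdot y}\quad(\omega\in S^2).$$

**Theorem 1.** *For every finite signed measure $\nu$, equation (1) has exactly one solution $V\in L^2(\mathbb R^3)$. The operator $P_V-P_0$ is the unique minimizer of $\mathcal E$ on $\mathcal Q$.*

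Define the backscattering amplitude and the spectral shift at the Fermi level by
$$f(\omega)=-\frac1{4\pi}\Big(\widehat V(2k_F\omega)-\lim_{\eta\downarrow0}\big(Ve_\omega,R_V(\mu+i\eta)Ve_\omega\big)\Big),$$
$$\xi=\frac{k_F}{4\pi^2}\widehat V(0)+\frac1\pi\lim_{\eta\downarrow0}\arg{\det}_2\big(1+VR_0(\mu+i\eta)\big).$$
The argument is continued from the value $0$ at $z=-\infty$. For integrable $V$ these are the standard expressions [17]. If $V$ is also radial, then $-\pi\xi=\sum_l(2l+1)\delta_l$, where $\delta_l$ are the phase shifts. The self-consistent $V$ is in general not integrable, so the existence of the limits is part of the next theorem.

**Theorem 2.** *Let $\nu$ have compact support and total charge $Z$. Let $V$ solve (1), and put $\rho=\rho[V]$. Then $f$ and $\xi$ are well defined, $f$ is Hölder continuous, and the following hold.*

*(a) Friedel oscillations. Let $\varepsilon_F=1+g/(32\pi^2k_F)$ and $\delta=1/256$. As $r\to\infty$, uniformly in $\omega\in S^2$,*
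$$\rho(r\omega)=-\frac{k_F}{4\pi^2\varepsilon_F}\,\frac{\operatorname{Re}\big(f(\omega)e^{2ik_Fr}\big)}{r^3}+O(r^{-3-\delta}),\qquad V(r\omega)=\frac{g}{4k_F^2}\rho(r\omega)+O(r^{-3-\delta}).$$

*(b) Perfect screening.* $\displaystyle\int_{|x|<L}\rho=Z+O(L^{-1})$.

*(c) Friedel sum rule.* $\xi=-Z$.

The number $\varepsilon_F$ is the Lindhard dielectric function at $2k_F$. It is absent from the classical formula for a fixed short-range potential, and it comes from the oscillating tail of $V$ itself. We have not optimized $\delta$. To our knowledge, Theorem 2 is new even for small smooth $\nu$.

**Theorem 3.** *Let $\nu$ have compact support, and let $f_\lambda$ be the amplitude for the impurity $\lambda\nu$. Then $\lambda\mapsto f_\lambda(\omega)$ is real analytic on all of $\mathbb R$, and*
$$f_\lambda(\omega)=\lambda\,\frac{g\,\widehat\nu(2k_F\omega)}{16\pi k_F^2\varepsilon_F}+O(\lambda^2).$$
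*In particular, for a point charge $Z\delta_0$ the rate $r^{-3}$ is exact for all $Z$ outside a discrete subset of $\mathbb R$.*

### 1.4 Method

We start from the idea of Cancès, Levitt and Thomas [5]. They express force constants through the screened Coulomb operator $W=(v_c^{-1}-\chi_0)^{-1}$, where $v_c$ is the Coulomb operator and $\chi_0$ the susceptibility. They then read off spatial decay from the singularities of its symbol. Their theorems concern insulators and positive temperature. For the free gas at zero temperature, they point out the singularity at $2k_F$ and leave the well-posedness of the defect problem open.

We write (1) exactly as $V=W(N(V)-\nu)$. The main new ingredient is the pointwise bound
$$|N(V)|\le C_V\,\big(|x|^{-2}*|V|^{4/3}\big)^{3/2},$$
valid for every $V\in L^2$. This bound is scale-critical in $L^2$. Combined with monotonicity and the positivity of $W^{-1}$, it gives existence for large data. It then gives decay, by a bootstrap like those used for critical elliptic equations.

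## 2. Quoted results

**(T1)** (Koch and Tataru [12].) If $V\in L^2(\mathbb R^3)$, then $H_V$ has no positive eigenvalue.

**(T2)** (Ionescu and Schlag [9, Theorem 1.3(d)]; for $V=0$, Kenig, Ruiz and Sogge [10].) If $V\in L^2(\mathbb R^3)$ and $\mu>0$ is not an eigenvalue of $H_V$, then
$$\sup_{0<\eta\le1}\|R_V(\mu+i\eta)\|_{L^{4/3}\to L^4}<\infty.$$

**(T3)** ([7, Theorems 2.1 and 2.3].) Every $Q\in\mathcal Q$ has a density $\rho_Q\in L^2+L^{5/3}$. If $V\in L^2\cap L^{5/2}$, then $P_V-P_0$ belongs to $\mathcal Q$ and minimizes $\mathcal L_V(Q):=\operatorname{Kin}(Q)+\int V\rho_Q$ on $\mathcal Q$.

**(T4)** (Browder, Hartman and Stampacchia; see [11, Chapter III].) Let $\mathcal A$ be a continuous monotone map from a real Hilbert space to its dual. Every closed ball contains a point $U$ such that $\langle\mathcal A(U),U'-U\rangle\ge0$ for all $U'$ in that ball.

We also use that the trace of a trace-class operator with continuous kernel is the integral of its diagonal [2].

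The substitution $V(x)=k_F^2V_1(k_Fx)$ reduces (1) to the case $k_F=1$. It replaces $g$ by $g/k_F$ and $f$ by $k_Ff$, and it preserves $Z$ and $\xi$. **From now on $k_F=\mu=1$.** We write $\langle x\rangle=(1+|x|^2)^{1/2}$.

## 3. The density map on $L^2$

For $E\ge1$, let $\Gamma$ be the polygonal path $-E\to-E+i\to1+i\to1$, without its endpoint $1$. For $0<\eta\le1$, let $\Gamma_\eta$ be its part up to $1+i\eta$, and put $\Gamma_0=\Gamma$. For $z\in\Gamma$ write $k=\sqrt z$ with $\kappa=\operatorname{Im}k>0$. Then
$$|k-1|\le|z-1|\lesssim\kappa,\qquad\int_\Gamma|z-1|^\beta e^{-\kappa r}|dz|\lesssim\langle r\rangle^{-1-\beta}\quad(\beta,r\ge0).\tag{2}$$
The kernel of $R_0(z)$ is $G_z(x-y)$, where $G_z(x)=e^{ik|x|}/(4\pi|x|)$. Put $G_{z,x}=G_z(x-\cdot)$.

**Lemma 4.** *Every $V_0\in L^2$ has a neighbourhood $\mathcal U$ in $L^2$ and constants $E,M$ such that, for $V,V'\in\mathcal U$ and $z\in\Gamma$,*
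$$H_V\ge1-E,\qquad\|R_V(z)\|_{4/3\to4}\le M,\qquad\|R_V(z)-R_{V'}(z)\|_{4/3\to4}\le M^2\|V-V'\|_2.$$

*Proof.* Sobolev's inequality gives $H_V\ge-C\|V\|_2^4$, which fixes $E$. On the last side of $\Gamma$, the norm $\|R_{V_0}(z)\|_{4/3\to4}$ is bounded by (T1) and (T2). On the other sides it is bounded because $R_{V_0}(z)$ maps $H^{-1}\supset L^{4/3}$ to $H^1\subset L^4$. Multiplication by $U\in L^2$ maps $L^4$ to $L^{4/3}$ with norm at most $\|U\|_2$. The Neumann series and the resolvent identity finish the proof. ∎

Let $T=(T(z))_{z\in\Gamma}$ be a bounded, weakly continuous family of operators $L^{4/3}\to L^4$. Define
$$\mathcal B^\eta_T(U,U')(x)=\frac1\pi\operatorname{Im}\int_{\Gamma_\eta}\big(UG_{z,x},T(z)\,U'G_{z,x}\big)\,dz,\qquad\mathcal B_T=\mathcal B_T^0,$$
$$K(x)=|x|^{-4/3}\langle x\rangle^{-2/3},\qquad\mathcal MU=\big(K*|U|^{4/3}\big)^{3/4}.$$

**Lemma 5.** *Uniformly in $\eta\in[0,1]$,*
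$$|\mathcal B_T^\eta(U,U')|\lesssim\sup_z\|T(z)\|_{4/3\to4}\;\mathcal MU\,\mathcal MU',\tag{3}$$
*and the integral converges absolutely wherever $\mathcal MU$ and $\mathcal MU'$ are finite. Moreover,*
$$\|\mathcal MU\|_s\lesssim\|U\|_p\qquad\text{for }\tfrac43<p\le2,\quad\tfrac1s=\tfrac1p-\tfrac14.\tag{4}$$
*Hence $\mathcal B_T$ is bounded from $L^2\times L^p$ and from $L^p\times L^2$ to $L^p$, for $\frac43<p\le2$.*

*Proof.* By (2), $\int_\Gamma|G_z(x)|^2|dz|\lesssim|x|^{-2}\langle x\rangle^{-1}=K(x)^{3/2}$. Minkowski's inequality in $L^{3/2}(\Gamma)$ gives
$$\Big(\int_\Gamma\|UG_{z,x}\|_{4/3}^2|dz|\Big)^{2/3}\le\int|U(y)|^{4/3}\Big(\int_\Gamma|G_z(x-y)|^2|dz|\Big)^{2/3}dy\lesssim(\mathcal MU)^{4/3}(x).$$
Now (3) follows by Cauchy–Schwarz in $z$. Since $K\le|x|^{-2}$, (4) is the Hardy–Littlewood–Sobolev inequality for $|U|^{4/3}\in L^{3p/4}$. The last claim follows from Hölder's inequality. ∎

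Put
$$N(V)=\mathcal B_{R_V}(V,V),\qquad\ell(x)=\frac{\sin2r-2r\cos2r}{32\pi^3r^4}\quad(r=|x|).$$
Since $\ell=(8\pi^3r^2)^{-1}\int_0^1t\sin(2tr)\,dt$, its Fourier transform at $|q|=s$ is the Lindhard function
$$\widehat\ell(s)=\frac1{4\pi^2s}\int_0^1t\log\Big|\frac{2t+s}{2t-s}\Big|dt=\frac1{8\pi^2}\Big(1+\frac{4-s^2}{4s}\log\Big|\frac{2+s}{2-s}\Big|\Big).\tag{5}$$
It is positive, bounded and continuous, with $\widehat\ell(0)=1/(4\pi^2)$ and $\widehat\ell(2)=1/(8\pi^2)$.

**Proposition 6.** *For all $V\in L^2$,*
$$\rho[V]=-\ell*V+N(V).\tag{6}$$
*The map $\rho:L^2\to L^2$ is locally Lipschitz, and $\|N(V)\|_2\lesssim\|V\|_2^2$ near $V=0$. Moreover,*
$$\big(V'-V,\rho[V']-\rho[V]\big)\le0\qquad(V,V'\in L^2).\tag{7}$$

*Proof.* By Lemmas 4 and 5, the right side of (6) is locally Lipschitz from $L^2$ to $L^2$, and $N$ satisfies the quadratic bound.

*Formula (6) for $V\in C_c^\infty$.* For $a>-E$ and $\eta>0$,
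$$\frac1\pi\operatorname{Im}\int_{\Gamma_\eta}\frac{dz}{a-z}=\frac12-\frac1\pi\arctan\frac{a-1}\eta=:\theta_\eta(a).$$
By (T1), $\theta_\eta(H_V)\to P_V$ strongly as $\eta\downarrow0$. The operator $R_V-R_0=-R_0VR_0+R_0VR_VVR_0$ has the kernel
$$d_V(z;x,y)=-(G_{z,x},VG_{z,y})+(VG_{z,x},R_V(z)VG_{z,y}).$$
This kernel is symmetric and continuous in $(x,y)$. By Lemma 4 it is bounded uniformly in $z,x,y$. Dominated convergence gives
$$P_V(x,y)-P_0(x,y)=\frac1\pi\operatorname{Im}\int_\Gamma d_V(z;x,y)\,dz.\tag{8}$$
Both sides are continuous, so we may set $x=y$. We have
$$e^{2ikr}=\frac d{dz}\Big[e^{2ikr}\Big(\frac k{ir}+\frac1{2r^2}\Big)\Big],\tag{9}$$
and the bracket is real at $z=-E$. Hence $\frac1\pi\operatorname{Im}\int_\Gamma G_z^2\,dz=\ell$, and (6) follows.

*Formula (6) in general.* Let $V_n\in C_c^\infty$ converge to $V$ in $L^2$. Then $(H_{V_n}+E)^{-1}$ converges in $\mathcal L(L^2,H^2)$, and hence in $\mathcal L(H^{-2},L^2)$. By (T1), the uniformly bounded operators $(H_{V_n}+E)P_{V_n}$ converge strongly to $(H_V+E)P_V$. So $P_{V_n}\delta_x\to P_V\delta_x$ in $L^2$, and $\rho[V_n]\to\rho[V]$ pointwise. The right side of (6) converges in $L^2$, so (6) holds for $V$.

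*Monotonicity.* By continuity we may assume $V,V'\in C_c^\infty$. Take a common $E$ and put $U=V'-V$. The operator $A=(H_V+E)^{-1/2}U(H_{V'}+E)^{-1/2}$ is Hilbert–Schmidt. So
$$\mathfrak m(I\times J)=\|\mathbf 1_I(H_V)A\mathbf 1_J(H_{V'})\|_{\rm HS}^2$$
defines a finite positive measure on $\mathbb R^2$. For $z\in\Gamma$,
$$\int U(x)(d_{V'}-d_V)(z;x,x)\,dx=-\operatorname{tr}(UR_VUR_{V'})=-\iint\frac{(a+E)(b+E)}{(a-z)(b-z)}\,d\mathfrak m(a,b).$$
Integrating over $\Gamma_\eta$ and using (8), we obtain
$$(U,\rho[V']-\rho[V])=\lim_{\eta\downarrow0}\iint\frac{\theta_\eta(a)-\theta_\eta(b)}{a-b}(a+E)(b+E)\,d\mathfrak m(a,b).$$
This is nonpositive because $\theta_\eta$ is decreasing. ∎

## 4. The screened Coulomb kernel

The operator $W$ is convolution with the function $w$ defined by
$$\widehat w(q)=\big(|q|^2/g+\widehat\ell(q)\big)^{-1}.$$
By (5), there is $c_0>0$ with
$$1/\widehat w(q)\ge c_0(1+|q|^2).\tag{10}$$
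So $W$ maps $L^2$ to $H^2$. By (6), equation (1) for $V\in L^2$ is equivalent to
$$V=w*N(V)-w*\nu.\tag{11}$$

**Lemma 7.** *We have $|w(x)|\lesssim|x|^{-1}\langle x\rangle^{-2}$, and $w=-\widehat w(2)^2\ell+O(|x|^{-7/2})$ at infinity. In particular $w\in L^p$ for $1<p<3$. The operator $W$ is bounded on $L^p$ for $1<p\le2$.*

*Proof.* The functions $\widehat\ell(s)$ and $\widehat w(s)$ are even and smooth on $\mathbb R\setminus\{\pm2\}$. Near infinity they are power series in $s^{-2}$ without constant term. Choose $c$ so that
$$u(s)=\widehat w(s)+\widehat w(2)^2\widehat\ell(s)-c(1+s^2)^{-1}$$
is $O(s^{-4})$ at infinity, together with its derivatives.

Near $s=2$, put $t=|s-2|$. By (5), $\widehat\ell'=O(|\log t|)$, $\widehat\ell''=O(t^{-1})$ and $\widehat\ell'''=O(t^{-2})$. Also $\widehat w-\widehat w(2)=O(t|\log t|)$, and
$$\big(\widehat w+\widehat w(2)^2\widehat\ell\big)'=-\frac{2s}g\widehat w^2-\big(\widehat w^2-\widehat w(2)^2\big)\widehat\ell'.$$
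Hence $u$ is $C^1$, with $u''=O(\log^2t)$ and $u'''=O(t^{-1}|\log t|)$.

It follows that $v(s)=su(s)$ belongs to $W^{2,1}(\mathbb R)$ and that $\|v''(\cdot+\tau)-v''\|_1\lesssim|\tau|^{1/2}$. The inverse Fourier transform of $u(|q|)$ is bounded, and it equals $(4\pi^2r)^{-1}\int_{\mathbb R}v(s)\sin(sr)\,ds$. Two integrations by parts and a shift by $\tau=\pi/r$ show that it is $O(r^{-7/2})$. Thus
$$w=-\widehat w(2)^2\ell+\frac{c\,e^{-r}}{4\pi r}+O(\langle r\rangle^{-7/2}),$$
which proves the pointwise claims.

Now decompose $w=w_0+\sum_{j\ge1}w_j$ smoothly and dyadically, with $w_0\in L^1$ and $w_j=w\,\psi(2^{-j}\cdot)$, where $\psi$ is supported in an annulus. Then $\|w_j\|_1\lesssim1$. Since $\widehat w\in C^{1/2}(\mathbb R^3)$ and $\int\widehat\psi=0$, we also have $\|\widehat{w_j}\|_\infty\lesssim2^{-j/2}$. By interpolation, the $L^p$ operator norms of convolution with $w_j$ are summable for $1<p\le2$. ∎

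## 5. Proof of Theorem 1

**Uniqueness.** If $V,V'\in L^2$ solve (1), then $U=V'-V$ belongs to $H^2$. By (7), $\|\nabla U\|_2^2=g(U,\rho[V']-\rho[V])\le0$. So $U=0$.

**Existence.** Let $\epsilon>0$ be small. For $m>0$ put
$$S=-g(m^2-\Delta)^{-1}\nu,\qquad\nu_m=m^2(m^2-\Delta)^{-1}\nu\in L^1\cap L^2.$$
Since $\|S\|_2=O(m^{-1/2})$, we can fix $m$ with $\|S\|_2\le\epsilon^2$. Then $V=S+U$ solves (1) if and only if
$$\mathcal A(U):=-g^{-1}\Delta U-\rho[S+U]+\nu_m=0.$$
By Proposition 6, $\mathcal A:H^1\to H^{-1}$ is continuous and monotone.

Let $\|U\|_{H^1}=L\ge2\epsilon$ and $t=\epsilon/L\le\frac12$. Apply (7) to $S+U$ and $S+tU$, and then apply (6) to the small potential $S+tU$. This gives
$$-(U,\rho[S+U])\ge-(U,\rho[S+tU])\ge t\,(U,\ell*U)-C_1\epsilon^2L,$$
with $C_1$ independent of $\epsilon$ and $L$. Since $\nu_m\in L^{6/5}$, Sobolev's inequality gives $|(\nu_m,U)|\le\frac1{2g}\|\nabla U\|_2^2+C_m$. By (10),
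$$\langle\mathcal A(U),U\rangle\ge t\big(g^{-1}\|\nabla U\|_2^2+(U,\ell*U)\big)-C_1\epsilon^2L-C_m\ge(c_0\epsilon-C_1\epsilon^2)L-C_m.$$
Take $\epsilon<c_0/C_1$, and then $L$ so large that the right side is positive. Apply (T4) to the ball $\|U\|_{H^1}\le L$. The choice $U'=0$ shows that the resulting point $U$ is interior. Therefore $\mathcal A(U)=0$.

**Minimality.** The rest of this section does not use the normalization of $k_F$. Put $\rho=\rho[V]$, $Q_V=P_V-P_0$ and $U=V+g\tilde\nu$. Then $-\Delta U=g(\rho-\tilde\nu)$. So $U\in H^2$ and $\rho-\tilde\nu\in\dot H^{-1}$. Since $\tilde\nu\in L^p$ for $1\le p<3$, we have $V\in L^2\cap L^{5/2}$.

For $Q\in\mathcal Q$ of finite energy, expanding the square gives
$$\mathcal E(Q)-\mathcal E(Q_V)=\mathcal L_V(Q)-\mathcal L_V(Q_V)+\frac g2\|\rho_Q-\rho\|^2_{\dot H^{-1}}.$$
The cross term here equals $\int U(\rho_Q-\rho)$, as one sees by approximating $U$ in $H^1$ by test functions. By (T3), $Q_V$ minimizes $\mathcal E$, and every minimizer $Q$ of $\mathcal E$ also minimizes $\mathcal L_V$.

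**Uniqueness of the minimizer.** Let $\gamma=P_0+Q$ for such a $Q$, and let $\mathfrak h$ be the sesquilinear form of $H_V-\mu$ on $H^1$. Since $Q^2\le Q^{++}-Q^{--}$, the range of $\gamma$ lies in $H^1$. For $\phi\in H^1$ with $\|\phi\|_2=1$, put $\Pi=|\phi\rangle\langle\phi|$. The operators
$$\gamma-\gamma\Pi\gamma,\qquad\gamma+(1-\gamma)\Pi(1-\gamma),\qquad e^{it\Pi}\gamma e^{-it\Pi}\quad(t\in\mathbb R)$$
lie between $0$ and $1$. They differ from $\gamma$ by finite-rank operators with range in $H^1$, so they are admissible. Minimality for $\mathcal L_V$ gives, respectively,
$$\mathfrak h(\gamma\phi,\gamma\phi)\le0,\qquad\mathfrak h((1-\gamma)\phi,(1-\gamma)\phi)\ge0,\qquad\mathfrak h(\gamma\phi,\phi)=\mathfrak h(\phi,\gamma\phi).$$
By polarization, the last identity shows that $\gamma$ commutes with $H_V$. The first inequality then gives $\gamma=0$ on $\operatorname{Ran}(1-P_V)$. The second, together with (T1), gives $\gamma=1$ on $\operatorname{Ran}P_V$. So $\gamma=P_V$. ∎

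## 6. A first decay estimate

From now on $\operatorname{supp}\nu\subset\{|x|\le r_0/2\}$ with $r_0\ge2$, and constants may depend on $r_0$. Let $X$ be the Banach space with norm
$$\|U\|_X=\|U\|_2+\operatorname*{ess\,sup}_{|x|\ge r_0}|x|^{11/4}|U(x)|.$$
It embeds in $L^p$ for $\frac87\le p\le2$.

**Proposition 8.** *The solution $V$ belongs to $X$.*

*Proof.* Write $\mathcal B=\mathcal B_{R_V}$ and $N=N(V)$. Constants may depend on $V$.

*Step 1: $V,N\in L^p$ for all $1<p\le2$.* We use a splitting in the manner of Brezis and Kato [1]. Fix $p\in(\frac43,2)$. Write $V=V_1+V_2$ with $V_1\in C_c^\infty$ and $\|V_2\|_2$ small. By (11),
$$V-W\mathcal B(V_2,V)=W\mathcal B(V_1,V)-w*\nu.$$
By Lemmas 5 and 7, the right side belongs to $L^p\cap L^2$. Also, the linear map $W\mathcal B(V_2,\cdot)$ has norm at most $\frac12$ on both $L^p$ and $L^2$. Its Neumann series therefore gives $V\in L^p$.

By (4), $\mathcal MV\in L^s$ for all $2<s\le4$. By (3), $N\in L^p$ for all $1<p\le2$. By (11) and Lemma 7, the same holds for $V$.

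*Step 2: pointwise decay.* For $L\ge r_0$ let $\sigma(L)=\sup_{|x|\ge L}|V(x)|$. The function $w*N$ is a convolution of two $L^2$ functions, so it is bounded and tends to zero at infinity. Also $|w*\nu|\lesssim|x|^{-3}$ for $|x|\ge r_0$. Hence $\sigma(L)$ is finite and tends to zero.

For $|x|\ge2L$, split the convolution with $K$ at $|y|=L$. Since $K\in L^{8/5}$,
$$(K*|V|^{4/3})(x)\le L^{-2}\|V\|_{4/3}^{4/3}+\sigma(L)^{5/6}\|K\|_{8/5}\|V\|_{4/3}^{1/2}.$$
By (3), $|N(x)|\lesssim L^{-3}+\sigma(L)^{5/4}$ for $|x|\ge2L$.

For $|x|\ge4L$, split $w*N$ at $|y|=2L$. Hölder's inequality gives
$$|w*N(x)|\lesssim L^{-3}L^{1/4}\|N\|_{12/11}+\big(L^{-3}+\sigma(L)^{5/4}\big)^{11/12}\|w\|_{24/23}\|N\|_2^{1/12}.$$
Therefore $\sigma(4L)\le CL^{-11/4}+C\sigma(L)^{55/48}$. For large $L$ the last term is at most $4^{-3}\sigma(L)$. So, for a fixed large $L$, the numbers $s_n=(4^nL)^{11/4}\sigma(4^nL)$ satisfy $s_{n+1}\le C'+4^{-1/4}s_n$, and they are bounded. Since $\sigma$ is nonincreasing, $V\in X$. ∎

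## 7. Functions with oscillating tails

Put $r_1=4r_0^2$. For $0<\delta\le\frac14$, let $\mathcal F_\delta$ be the space of $F\in L^2$ for which there is $a_F\in C^\delta(S^2;\mathbb C)$ with
$$\big|F(r\omega)-r^{-3}\operatorname{Re}\big(a_F(\omega)e^{2ir}\big)\big|\le Cr^{-3-\delta}\qquad(r\ge r_1).$$
The amplitude $a_F$ is unique. The norm of $F$ is the sum of $\|F\|_2$, $\|a_F\|_{C^\delta}$ and the best constant $C$.

The functions $\ell$, $w$ and $w*\nu$ belong to $\mathcal F_{1/4}$. This follows from Lemma 7 and from $|r\omega-y|=r-\omega\cdot y+O(1/r)$ on $\operatorname{supp}\nu$. We have $a_\ell=-1/(16\pi^3)$.

### 7.1 Convolutions

**Lemma 9.** *(i) If $F\in\mathcal F_\delta$, then $\widehat F(q)$ exists for every $q$, and $\|\widehat F\|_{C^{\delta/2}(\mathbb R^3)}\lesssim\|F\|_{\mathcal F_\delta}$.*

*(ii) Convolution is bounded from $\mathcal F_\delta\times\mathcal F_\delta$ to $\mathcal F_{\delta/8}$, and*
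$$a_{F_1*F_2}(\omega)=a_{F_1}(\omega)\widehat{F_2}(2\omega)+a_{F_2}(\omega)\widehat{F_1}(2\omega).\tag{12}$$

*Proof.* Normalize the functions to have norm one.

(i) For $L\le L'\le2L$ we have $|\int_L^{L'}e^{is\tau}ds/s|\lesssim\min(1,(L|\tau|)^{-1})\le(L|\tau|)^{-1/2}$. Also $\int_{S^2}|2\pm q\cdot\omega|^{-1/2}d\omega$ is bounded uniformly in $q$. Using polar coordinates and summing over dyadic shells, we find that the limit exists and that
$$\sup_q\Big|\widehat F(q)-\int_{|y|<L}F(y)e^{-iq\cdot y}dy\Big|\lesssim L^{-\delta}\qquad(L\ge r_1).\tag{13}$$
In particular $\widehat F$ is bounded. The truncated integral has Lipschitz constant $O(L)$ in $q$. For $q$ close to $q'$, the choice $L=|q-q'|^{-1/2}$ gives the Hölder bound.

(ii) The function $F_1*F_2$ is bounded, and by (i) it belongs to $L^2$. So it suffices to consider $x=r\omega$ with $r$ large. Put $D=r^{1/4}$. Let $\chi$ be a smooth radial cutoff, equal to $1$ for $|y|\le1$ and to $0$ for $|y|\ge2$. Insert into $\int F_1(y)F_2(x-y)\,dy$ the partition
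$$1=\chi(y/D)+\chi((x-y)/D)+\psi(y).$$

*The first two pieces.* For $|y|\le2D$,
$$F_2(x-y)=r^{-3}\operatorname{Re}\big(a_{F_2}(\omega)e^{2ir}e^{-2i\omega\cdot y}\big)+O(r^{-3-3\delta/4}).$$
Also $\int_{|y|\le2D}|F_1|\lesssim\log r$. The cutoff $\chi(\cdot/D)$ is an average of sharp radial cutoffs, so (13) applies. The first piece is therefore
$$r^{-3}\operatorname{Re}\big(a_{F_2}(\omega)\widehat{F_1}(2\omega)e^{2ir}\big)+O(r^{-3-\delta/4}).$$
The second piece is symmetric. Together they give the amplitude (12), which is Hölder continuous by (i).

*The third piece.* Put
$$\Omega=\{y:\min(|y|,|x-y|)\ge D/2\},\qquad J(y)=|y|^{-3}|x-y|^{-3}.$$
Then $\int_\Omega J\lesssim r^{-3}\log r$. Replacing $F_1$ and $F_2$ by their leading terms costs $O(D^{-\delta}r^{-3}\log r)$. There remain four integrals $\int Ae^{i\Phi}dy$, where
$$\Phi(y)=2(\pm|y|\pm|x-y|),\qquad A(y)=\psi(y)J(y)\,\alpha_1\Big(\frac y{|y|}\Big)\,\alpha_2\Big(\frac{x-y}{|x-y|}\Big),$$
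and $\alpha_1,\alpha_2$ are bounded in $C^\delta$.

Let $h=D^{1/3}$ and $|u|\le h$. Then $A(y+u)=0$ for $y\notin\Omega$. For $y\in\Omega$,
$$|A(y+u)-A(y)|\lesssim(h/D)^\delta J(y),\qquad|\Phi(y+u)-\Phi(y)-u\cdot\nabla\Phi(y)|\lesssim h^2/D.$$
Translate $y$ by $u$ and average over $|u|\le h$. The average of $e^{iu\cdot p}$ is $O(1/(h|p|))$, so
$$\Big|\int Ae^{i\Phi}\Big|\lesssim\Big(\Big(\frac hD\Big)^\delta+\frac{h^2}D\Big)\frac{\log r}{r^3}+\frac1h\int_\Omega\frac J{|\nabla\Phi|}.$$
Unit vectors satisfy $|e\pm e'|\ge|e\times e'|$. Hence $|\nabla\Phi(y)|\ge|x\times y|/(|y||x-y|)$. By symmetry we may restrict the last integral to $|y|\le|x-y|$, where $|x-y|\ge(r+|y|)/3$. This gives
$$\int_\Omega\frac J{|\nabla\Phi|}\lesssim\frac1r\int_{S^2}\frac{d\omega'}{|\omega\times\omega'|}\int_{D/2}^\infty\frac{ds}{s(r+s)^2}\lesssim\frac{\log r}{r^3}.$$
Since $(h/D)^\delta=r^{-\delta/6}$ and $h^2/D=1/h=r^{-1/12}$, the third piece is $O(r^{-3-\delta/8})$. ∎

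### 7.2 The nonlinear term

Let $Y$ be the complex space $L^{8/7}\cap L^{4/3}$. Let $\mathcal T$ be the Banach space of families $T=(T(z))_{z\in\Gamma}$ for which there is $M$ with
$$\|T(z)\|_{4/3\to4}\le M,\qquad|(\phi,(T(z)-T(z'))\psi)|\le M|z-z'|^{1/2}\|\phi\|_Y\|\psi\|_Y.$$
The norm is the least such $M$. For $\phi,\psi\in Y$, the limit of $(\phi,T(z)\psi)$ as $z\to1$ exists. We denote it by $(\phi,T(1)\psi)$.

**Lemma 10.** *Let $V\in X$, and take $\Gamma$ as in Lemma 4. Then $R_V\in\mathcal T$, and $U\mapsto R_{V+U}$ is real analytic from a neighbourhood of $0$ in $X$ to $\mathcal T$.*

*Proof.* On $\Gamma$ we have $\|G_z-G_{z'}\|_\infty\lesssim|z-z'|$. Interpolating this $L^1\to L^\infty$ bound with the $L^{4/3}\to L^4$ bound gives
$$\|R_0(z)-R_0(z')\|_{8/7\to8}\lesssim|z-z'|^{1/2}.$$
Since $X\subset L^{8/5}\cap L^2$, multiplication by an element of $X$ maps $L^4$ to $Y$. So $1-VR_V(z)$ is bounded on $Y$, uniformly in $z$. The resolvent identity gives
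$$(\phi,(R_V(z)-R_V(z'))\psi)=\big((1-VR_V(z))\phi,\ (R_0(z)-R_0(z'))(1-VR_V(z'))\psi\big).$$
Hence $R_V\in\mathcal T$.

The same mapping property and the product rule for differences give $\|TUT'\|_{\mathcal T}\lesssim\|T\|_{\mathcal T}\|U\|_X\|T'\|_{\mathcal T}$. So the series $R_{V+U}=\sum_nR_V(-UR_V)^n$ converges in $\mathcal T$ for small $\|U\|_X$. ∎

**Lemma 11.** *The trilinear map $(T,U,U')\mapsto\mathcal B_T(U,U')$ is bounded from $\mathcal T\times X\times X$ to $\mathcal F_{1/4}$. Its amplitude is*
$$a(\omega)=-\frac{b(\omega)}{16\pi^3},\qquad b(\omega)=(Ue_\omega,T(1)U'e_\omega).$$
*More generally, with $k_\eta=\sqrt{1+i\eta}$, we have uniformly in $\eta\in[0,1]$*
$$\mathcal B_T^\eta(U,U')(r\omega)=r^{-3}\operatorname{Re}\big(a(\omega)e^{2ik_\eta r}\big)+O(r^{-13/4})\qquad(r\ge r_1).\tag{14}$$

*Proof.* Normalize $T,U,U'$ to have norm one. The $L^2$ bound is in Lemma 5. Since $\||y|^{1/4}U\|_{4/3}\lesssim1$, and likewise for $U'$, the function $b$ is bounded in $C^{1/4}$. It remains to prove (14).

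Let $x=r\omega$. Put $U_<=U\mathbf 1_{|y|\le\sqrt r}$ and $U_>=U-U_<$. The definition of $X$ gives
$$\|U_>\|_{4/3}\lesssim r^{-1/4},\qquad\|\langle y\rangle^2U_<\|_{4/3}\lesssim r^{3/4},\qquad\mathcal MU_<(x)\lesssim r^{-3/2}.$$
Splitting at $|x-y|=r/2$ gives
$$(\mathcal MU_>)^{4/3}(x)\lesssim r^{-2}r^{-1/3}+r^{-11/3}\,r,$$
so $\mathcal MU_>(x)\lesssim r^{-7/4}$. By (3), replacing $U,U'$ by $U_<,U'_<$ costs $O(r^{-13/4})$.

For $|y|\le\sqrt r$, put $d=|x-y|-r$. Then $|d|\le|y|\le r/2$ and $|d+\omega\cdot y|\lesssim|y|^2/r$. By (2),
$$|e^{ik|x-y|}-e^{ikr}e^{id}|\le|k-1|\,|y|\,e^{-\kappa r/2}\lesssim r^{-1}|y|\,e^{-\kappa r/4}.$$
Therefore
$$\Big|G_z(x-y)-\frac{e^{ikr}}{4\pi r}e_\omega(y)\Big|\lesssim r^{-2}\langle y\rangle^2e^{-\kappa r/4}.$$
With the bounds on $U_<$ and $U_>$, this yields
$$\Big\|U_<G_{z,x}-\frac{e^{ikr}}{4\pi r}Ue_\omega\Big\|_{4/3}\lesssim r^{-5/4}e^{-\kappa r/4}.$$
Since $Ue_\omega$ and $U'e_\omega$ are bounded in $Y$, we conclude that
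$$(U_<G_{z,x},T(z)U'_<G_{z,x})=\frac{e^{2ikr}b(\omega)}{16\pi^2r^2}+O\Big(r^{-2}e^{-\kappa r/2}\big(r^{-1/4}+|z-1|^{1/2}\big)\Big).$$
By (2), the error integrates to $O(r^{-13/4})$. By (9) and (2),
$$\int_{\Gamma_\eta}e^{2ikr}dz=\frac{e^{2ik_\eta r}}{ir}+O(r^{-2}).$$
Taking $\frac1\pi\operatorname{Im}$ gives (14). ∎

## 8. Proof of Theorem 2

By Proposition 8 and Lemmas 10 and 11, $N=N(V)$ belongs to $\mathcal F_{1/4}$, with
$$a_N(\omega)=-\frac{(Ve_\omega,R_V(1+i0)Ve_\omega)}{16\pi^3}.$$
By (11) and Lemma 9, $V\in\mathcal F_{1/32}$. By (6) and Lemma 9, $\rho\in\mathcal F_{1/256}$. In particular $f$ is well defined and Hölder continuous.

**(a)** Apply (12) to $\rho=N-\ell*V$. This gives
$$a_\rho+\widehat\ell(2)\,a_V=a_N+\frac{\widehat V(2\omega)}{16\pi^3}=-\frac{f}{4\pi^2}.$$
As $n\to\infty$, the functions $y\mapsto(n\pi)^3V(n\pi\omega+y)$ converge locally uniformly to $\operatorname{Re}(a_V(\omega)e^{2i\omega\cdot y})$. The analogous statement holds for $\rho$. Passing to the limit in (1) gives $4a_V=ga_\rho$. Since $1+g\widehat\ell(2)/4=\varepsilon_F$, we obtain
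$$a_\rho=-\frac f{4\pi^2\varepsilon_F},\qquad a_V=\frac g4a_\rho.\tag{15}$$

**(b)** By (a), $|V|+|\Delta V|\lesssim|x|^{-3}$ at infinity. The interior gradient estimate for Poisson's equation gives $|\nabla V|\lesssim|x|^{-3}$. By (1),
$$\int_{|x|<L}\rho-Z=-\frac1g\int_{|x|=L}\partial_rV=O(L^{-1}).$$

**(c)** By Lemma 9(i), all terms of $\widehat\rho=\widehat N-\widehat\ell\,\widehat V$ are continuous. At $q=0$, part (b) gives
$$Z=\widehat N(0)-\frac{\widehat V(0)}{4\pi^2}.\tag{16}$$
It remains to compute $\widehat N(0)$. Put $N^\eta=\mathcal B^\eta_{R_V}(V,V)$. For $\eta>0$ and $z\in\Gamma_\eta$, Young's inequality gives
$$\int\|UG_{z,x}\|_{4/3}^2\,dx=\big\||G_z|^{4/3}*|U|^{4/3}\big\|_{3/2}^{3/2}\le C_\eta\|U\|_2^2.\tag{17}$$
We claim that
$$\int(VG_{z,x},R_VVG_{z,x})\,dx=\operatorname{tr}(R_0VR_VVR_0)=-\frac d{dz}\log{\det}_2(1+VR_0(z)).$$
For $V\in C_c^\infty$, the first equality is the trace formula for a continuous kernel. Both of its sides are continuous in $V\in L^2$, by (17), Lemma 4 and $\|VR_0(z)\|_{\rm HS}\le C_\eta\|V\|_2$. The second equality follows from $(\log\det_2(1+A))'=\operatorname{tr}[((1+A)^{-1}-1)A']$ and $(1+VR_0)^{-1}=1-VR_V$.

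The determinant is real and positive for $z\le-E$. Fubini's theorem, justified by (17), now gives
$$\int N^\eta=-\frac1\pi\arg{\det}_2\big(1+VR_0(1+i\eta)\big).$$

Let $\eta\downarrow0$. By Lemma 5, $N^\eta\to N$ almost everywhere. On $|x|\le r_1$, the functions $N^\eta$ are dominated by $C(\mathcal MV)^2\in L^2$. On $|x|\ge r_1$, the remainder in (14) converges almost everywhere and is dominated by the integrable function $Cr^{-13/4}$. The leading term in (14) has integral
$$\operatorname{Re}\Big(\int_{S^2}a_N\,d\omega\int_{r_1}^\infty e^{2ik_\eta r}\frac{dr}r\Big).$$
One integration by parts shows that this converges to the corresponding improper integral at $\eta=0$. Hence $\int N^\eta\to\widehat N(0)$. So the limit defining $\xi$ exists, and (16) reads $Z=-\xi$. ∎

## 9. Proof of Theorem 3

By Lemmas 10 and 11, $N:X\to\mathcal F_{1/4}$ is real analytic. By Lemma 9 and (10), $W$ maps $\mathcal F_{1/4}$ boundedly into $\mathcal F_{1/32}\cap H^2$. This space embeds compactly in $X$, because its bounded sets are equicontinuous and uniformly $O(\langle x\rangle^{-3})$. So
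$$\Psi(\lambda,V)=V-w*N(V)+\lambda\,w*\nu$$
is real analytic from $\mathbb R\times X$ to $X$, and $\partial_V\Psi$ is the identity plus a compact operator.

Suppose $\partial_V\Psi(\lambda,V)U=0$. Then $U\in H^2$, and by (6)
$$-\Delta U=g\lim_{t\to0}\frac{\rho[V+tU]-\rho[V]}t\quad\text{in }L^2.$$
By (7), $\|\nabla U\|_2^2\le0$, so $U=0$. By the Fredholm alternative, $\partial_V\Psi$ is invertible everywhere.

For each $\lambda$, the solution $V_\lambda$ is unique and belongs to $X$. The analytic implicit function theorem therefore shows that $\lambda\mapsto V_\lambda\in X$ is real analytic on $\mathbb R$. By (11), it is also analytic with values in $\mathcal F_{1/32}$. By (15), $\lambda\mapsto f_\lambda(\omega)$ is analytic.

At $\lambda=0$ we have $V_\lambda=-\lambda\,w*\nu+O(\lambda^2)$, both in $X$ and in $\mathcal F_{1/32}$. The definition of $f$ gives
$$f_\lambda(\omega)=\frac\lambda{4\pi}\widehat w(2)\,\widehat\nu(2\omega)+O(\lambda^2),\qquad\widehat w(2)=\frac g{4\varepsilon_F}.$$
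For $\nu=\delta_0$, uniqueness makes $V_\lambda$ radial, so $f_\lambda$ does not depend on $\omega$. Its derivative at $\lambda=0$ is nonzero, so its zeros form a discrete set. ∎
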